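\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathcal F}\newcommand{\G}{\mathcal G}\newcommand{\cE}{\mathcal E}
\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\law}{\operatorname{law}}\newcommand{\dist}{\operatorname{dist}}
\newcommand{\KL}{\operatorname{KL}}\newcommand{\cost}{\operatorname{cost}}
\numberwithin{equation}{section}

\begin{document}
\title[Fourier Series beyond $L\log L$]{The pointwise convergence of Fourier Series beyond $L\log L$\\ An entropy cascade for the full Carleson operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Fourier series of every function in the class $L\log L\,\exp(-c\sqrt{\log\log L})$ converges almost everywhere. We also show that the partial sums of every integrable function are $o(\log n\,\exp(-c\sqrt{\log\log n}))$ almost everywhere.

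Two tools drive the proof:
\begin{enumerate}
\item the \emph{conflict}, an entanglement entropy attached to a weighted character table;
\item a \emph{cascade} of noisy observations of the frequency, which makes the gains from separated ranges of scales multiply.
\end{enumerate}
\end{abstract}
\maketitle

\section{Introduction}

How little integrability ensures that a Fourier series converges almost everywhere? Let $\T=\mathbb R/\Z$, and let $S_nf$ be the $n$-th symmetric partial sum of the Fourier series of $f$.

\medskip
\noindent\textbf{Main Theorem.} \emph{There is an absolute constant $c>0$ such that, with $\omega(u)=u\,e^{-c\sqrt{\log u}}$, the following hold.}

i) \emph{If $\int_\T|f|\,\omega(\log(e+|f|))<\infty$, then $S_nf\to f$ almost everywhere.}

ii) \emph{If $f\in L^1(\T)$, then $S_nf(x)=o(\omega(\log n))$ for almost every $x$.}

\medskip
The gain over $L\log L$, and over Hardy's bound $o(\log n)$, is larger than every power of the iterated logarithm. It is smaller than every power of the logarithm, so we fall short of the conjectured class $L\sqrt{\log L}$.

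The proof rests on an inequality for martingales of Fourier coefficients on finite abelian groups (Theorem B below). There are three steps behind it.
\begin{itemize}
\item We show that large Fourier coefficients force a small \emph{conflict} on a sub-rectangle of the character table. This is the Main Lemma. It needs no Freiman type theorem and no bound on the torsion.
\item We add noise to the frequency. If the noise has small conflict with the input, then the oscillation of the Fourier coefficient is controlled by the information that survives the noise.
\item We examine about $\sqrt{\log n}$ ranges of scales. In each range, either a fixed fraction of the frequencies is incompatible with the input and can be discarded, or the surviving information can be cut by a fixed factor. The \emph{cascade} multiplies these factors.
\end{itemize}

\subsection{Historical background}
Kolmogorov \cite{Kol} found an integrable function whose Fourier series diverges almost everywhere. Carleson \cite{Ca} proved convergence in $L^2$, and Hunt \cite{Hu} in $L^p$ for $p>1$. Sj\"olin \cite{Sj} reached $L\log L\log\log L$, and Antonov \cite{An} reached $L\log L\log\log\log L$. Lie \cite{Li1} recovered these results by time-frequency methods, and Di Plinio and Fragkos \cite{DF} proved weak $L^p$ bounds of order $(p-1)^{-1}$. A recent preprint of OpenAI \cite{OAI} obtains convergence in $L\log L$. It is the work closest to ours.

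On the negative side, Konyagin \cite{Kon} constructed divergent series in the classes $\varphi(L)$ with $\varphi(u)=o(u\sqrt{\log u/\log\log u})$. Gabdullin \cite{Ga} has extended this to $\varphi(u)=o(u\sqrt{\log u})$. For integrable functions, the bound $S_nf=o(\log n)$ is due to Hardy \cite{Ha}; see \cite{Ga} for its history.

\subsection{The main question. Main results}
Lie \cite{Li2} asks for the largest space on which the Carleson operator
$$\mathcal Cf(x)=\sup_{N\in\Z}\Big|\,\mathrm{p.v.}\!\int_\T e^{2\pi iN(x-y)}\cot(\pi(x-y))f(y)\,dy\Big|$$
is of weak type. His Conjecture 1 places the threshold at $L\sqrt{\log L}$, and he predicts that progress will require additive combinatorics. The Main Theorem follows from the next estimate, in which $Mf$ is the uncentered maximal function of the periodic extension of $f$.

\medskip
\noindent\textbf{Theorem A.} \emph{There is $c_0>0$ with the following property. Let $d$ be large and $B=B(d)=e^{c_0\sqrt{\log d}}$. If $0\le f\le e^d$ and $\int_\T f=1$, then}
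$$\int_{\{Mf\le B\}}\mathcal Cf\lesssim d/B .$$

Let $\Gamma$ be a finite abelian group with dual $G$, and write $\chi_\zeta(\phi)$ for the pairing. For a probability law $\beta$ on $G$, set $\widehat\beta(\zeta)=\sum_\phi\beta(\phi)\chi_\zeta(\phi)$.

\medskip
\noindent\textbf{Theorem B.} \emph{There is $c_1>0$ with the following property. Let $\log|\Gamma|\le n$. Let $\xi\in\Gamma$ and $\phi\in G$ be random variables, let $\F_0\subseteq\dots\subseteq\F_n$ be finite $\sigma$-algebras, and put $\beta_k=\law(\phi\mid\F_k)$. Then}
$$\E\sum_{k<n}|\widehat\beta_{k+1}(\xi)-\widehat\beta_k(\xi)|^2\lesssim n\,e^{-c_1\sqrt{\log n}} .$$

The trivial bound is $4n$. The frequency $\xi$ may depend on the whole future, as does the linearizing function of $\mathcal C$.

Several ideas are borrowed. The form of Theorem A, the summation over layers, the use of Petermichl's dyadic shift \cite{Pe} in this problem, and the lists of signed sums follow \cite{OAI}. Our bound for those lists is a form of Chang's lemma \cite{Ch}. The Main Lemma is an entropic relative of approximate duality \cite{BR}, and its use of high moments is in the spirit of \cite{KM}. Entropies of sums and of their fibres are used as in \cite{Ta,GGMT}. Section \ref{main} uses Uhlmann's comparison of purifications \cite{Uh}.

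\subsection{Structure of the paper}
\begin{itemize}
\item Section \ref{prep} contains two selection lemmas.
\item Sections \ref{redA} and \ref{discr} reduce the Main Theorem to Theorem A, and Theorem A to Theorem B.
\item Section \ref{conf} introduces the conflict and proves the Main Lemma.
\item Section \ref{reg} regularizes the variables $\phi$ and $\xi$.
\item Section \ref{casc} builds the cascade.
\item Sections \ref{err} and \ref{main} treat the error terms and the main term of Theorem B.
\end{itemize}

\section{Preparatives}\label{prep}

Logarithms are natural and implicit constants are absolute. We write $H$, $I$ and $\KL$ for entropy, mutual information and relative entropy, and use their standard properties. If $\alpha_k$ is the conditional law, given $\F_k$, of a variable with at most $e^\Lambda$ values, then Pinsker's inequality and the chain rule give
\begin{equation}\label{pinsker}
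\E\Big[\sum_{k\ge k_0}\|\alpha_{k+1}-\alpha_k\|_1^2\,\Big|\,\F_{k_0}\Big]\le2\Lambda .
\end{equation}

\begin{lem}\label{sel}
For each $e$ in a countable set, let $(a_k(e))_{k\le n}$ be nonnegative and adapted, with $\E[\sum_{j\ge k}a_j(e)\mid\F_k]\le A$ for all $k$. For any random index $\eta$ and any law $\mu$ on the indices,
$$\E\sum_ka_k(\eta)\le2A\big(\log2+\E\,\KL(\law(\eta\mid\F_n)\,\|\,\mu)\big).$$
\end{lem}
\begin{proof}
Expanding and ordering the factors gives $\E(\sum_k a_k(e))^p\le p!A^p$. Hence $\E\exp(\sum_k a_k(e)/2A)\le2$. Now apply the inequality $\int X\,dP\le\KL(P\|P')+\log\int e^XdP'$, with $P'$ the law under which the index is independent of $\F_n$ and has law $\mu$.
\end{proof}

With $m$ indices, the last term in the lemma can be replaced by $\log m$. The hypothesis holds with $A=5$ for $a_k=\|X_k-X_{k-1}\|^2$, when $X$ is a Hilbert-valued martingale bounded by $1$.

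\begin{lem}\label{trans}
Let $(\F_k)$ be the dyadic filtration, with Rademacher functions $r_k$. For $1\le e\le m$, $m\ge2$, let $b_k(e)$ be $\F_{k+1}$-measurable. For any random index $\eta$,
$$\E\max_p\Big|\sum_{k<p}b_k(\eta)r_{k+2}\Big|\lesssim\Big(\log m\cdot\E\sum_k|b_k(\eta)|^2\Big)^{1/2}.$$
\end{lem}
\begin{proof}
Let $X_p$ be plus or minus the real or imaginary part of $\sum_{k<p}b_k(e)r_{k+2}$, and let $u>0$. The exponential of $uX_p-\frac{u^2}2\sum_{k<p}|b_k(e)|^2$ is a supermartingale. So this expression ever exceeds $s$ with probability at most $e^{-s}$. A union bound over the $4m$ processes bounds the left side by a constant times $u^{-1}\log m+u\,\E\sum|b_k(\eta)|^2$. Optimize in $u$.
\end{proof}

\section{Reducing the Main Theorem to Theorem A}\label{redA}

Take $c=c_0/2$ and assume $f\ge0$. Recall that $\sup_n|S_ng|\lesssim\mathcal Cg+\|g\|_1$ almost everywhere. Put $d_j=3\cdot2^j$ and $B_j=B(d_j)$, and note that $\sum_jB_j^{-1}<\infty$.

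For i), let $f_0=f1_{\{f\le e\}}$. For $j\ge1$ let
$$f_j=f\,1_{\{e^{2^{j-1}}<f\le e^{2^j}\}},\qquad g_j=f_j+e^{-2^j},\qquad m_j=\|g_j\|_1 .$$
Then $g_j/m_j\le e^{d_j}$, and the hypothesis gives $\sum_jm_jd_j/B_j<\infty$. The sets $\{Mg_j>B_jm_j\}$ have measure $O(B_j^{-1})$. By Theorem A and the Borel--Cantelli lemma, $\sum_j\sup_n|S_nf_j|<\infty$ almost everywhere. Carleson's theorem applies to each $f_j$, and dominated convergence in $j$ proves i).

For ii), let $\|f\|_1=1$ and $N=\lfloor e^{2^j}\rfloor$. For $n\le N$ we have $S_nf=S_n(2F_{2N+1}*f-F_N*f)$, where $F_N$ is the Fej\'er kernel. Both convolutions have integral $1$ and are at most $e^{d_j}$. By Theorem A, $\max_{n\le N}|S_nf|\lesssim j^2d_j/B_j$ outside a set of measure $O(B_j^{-1}+j^{-2})$. The Borel--Cantelli lemma gives ii).

\section{Operator discretization. Reducing Theorem A to Theorem B}\label{discr}

\subsection{Removing the bound on the number of steps}

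\begin{lem}\label{dyB}
Let $(\F_k)$ be a dyadic filtration of any finite depth, and let $\log|\Gamma|\le\Lambda$ with $\Lambda\ge2$. Then, with $c_2=c_1/4$,
$$\E\sum_k|\widehat\beta_{k+1}(\xi)-\widehat\beta_k(\xi)|^2\lesssim\Lambda e^{-c_2\sqrt{\log\Lambda}} .$$
\end{lem}
\begin{proof}
Let $\alpha_k=\law(\xi\mid\F_k)$ and $\varepsilon=e^{-c_2\sqrt{\log\Lambda}}$. The function $q_k=|\widehat\beta_{k+1}-\widehat\beta_k|^2$ on $\Gamma$ is $\F_k$-measurable and at most $\|\beta_{k+1}-\beta_k\|_1^2$.

Set $s_0=0$. Let $s_{2i+1}$ be the first $k\ge s_{2i}$ at which one of the two possible values of $\alpha_{k+1}$ has $\ell^1$ distance more than $\varepsilon$ from $\alpha_{s_{2i}}$, and let $s_{2i+2}=s_{2i+1}+1$. Truncate these stopping times at the final time. By \eqref{pinsker}, the expected number of completed cycles is $O(\Lambda\varepsilon^{-2})$. So for $n=\lceil\Lambda\varepsilon^{-3}\rceil$, the time $s_n$ is not final with probability $O(\varepsilon)$. By \eqref{pinsker} again, the steps after $s_n$ contribute $O(\varepsilon\Lambda)$.

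Consider $[s,s']=[s_{2i},s_{2i+1}]$. Its contribution is $\E\sum_{s\le k<s'}\int q_k\,d\alpha_k$. Replace $\alpha_k$ by $\alpha_s$. By orthogonality we get $\E\int|\widehat\beta_{s'}-\widehat\beta_s|^2d\alpha_s$. Now replace $\alpha_s$ by $\alpha_{s'}$. By \eqref{pinsker} for $\beta$, the replacements cost $O(\varepsilon\Lambda)$ in total. The other intervals are single steps. Theorem B for $(\F_{s_i})_{i\le n}$ finishes the proof.
\end{proof}

\subsection{The dyadic model}
Let $I_0$ be an interval on which $f$ has average at most $B$. Give it normalized Lebesgue measure and the dyadic filtration. A dyadic interval is \emph{live} if $f$ has average at most $B$ on it and on all its ancestors.

Write $e_\lambda(y)=e^{2\pi i\lambda y}$. Let $z_k(\lambda)$ be the martingale $\E[fe_\lambda\mid\F_k]$, stopped at the first interval that is not live. Then $|z_k|\le2B$. Put
$$\Delta_k(\lambda)=z_{k+1}(\lambda)-z_k(\lambda),\qquad T^\lambda=\sum_{k<\bar k}\Delta_k(\lambda)r_{k+2}.$$

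\begin{prop}\label{model}
If $c_0\le c_2/25$, then $\E\max_{\lambda\in\mathcal L}|T^\lambda|\lesssim d/B$ for every depth $\bar k$ and every finite $\mathcal L\subset\mathbb R$.
\end{prop}

Let us deduce Theorem A. If $Mf(x)\le B$, no stopping occurs above $x$. Average $T^\lambda(x)$ over the intervals $I_0\ni x$ of length $l$, uniformly in position, and integrate over $l\in[1/2,1]$ against $dl/l$. The result is the convolution of $fe_\lambda$ with
$$\frac1u\int_{|u|}^{2^{\bar k}|u|}\kappa(s)\,ds,\qquad\text{where}\quad\kappa(s)=\int r_1(t)\,(r_1r_2)(t+s)\,dt .$$
Here $r_1,r_2$ are the Rademacher functions of $[0,1)$, extended by zero. The function $\kappa$ is odd, bounded and supported in $[-1,1]$. Also
$$\int_0^1\kappa=\int_0^1r_1r_2(t)\min(t,1-t)\,dt=-\tfrac18 .$$
So the convolution equals $-\frac18\int_{2^{-\bar k}<|u|<1}(fe_\lambda)(x-u)\,du/u+O(Mf(x))$. Integrate the maximum over $\lambda\in\mathcal L$ on $\{Mf\le B\}$. Let $\bar k\to\infty$ by Fatou's lemma, and let $\mathcal L$ increase to $\Z$. Since $\pi\cot(\pi u)-1/u$ is bounded for $|u|\le1/2$, Theorem A follows.

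\subsection{Frequency lists}
A \emph{node} is a live interval of generation less than $\bar k$. For a node $I$, let $s_I(\lambda)$ be the larger modulus of the averages of $fe_\lambda$ on its two children. Put $\theta_i=B^{-3\cdot2^i}$ for $i\geq 0$.

Let $\epsilon$ be the largest power of two with $\epsilon\le\theta_0/(8B)$. A node $I$ is \emph{bad} if it contains a non-live interval of length $\epsilon|I|$, and \emph{good} otherwise. Each maximal non-live interval $Q$ accounts for bad nodes of total length at most $2|Q|/\epsilon$. Hence
\begin{equation}\label{bad}
\text{the expected number of bad nodes above a point is }O(B^4).
\end{equation}

We visit the nodes from the top down and attach frequencies from $\mathcal L$ to them, forming several lists. The entries \emph{seen} at $I$ are those attached to $I$ or to an ancestor. A list accepts nothing more once the number of entries seen reaches its cap.
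\begin{itemize}
\item \emph{List $i$}, for $i\ge0$, has cap $A_i=\lceil2^{i+6}Be^d\theta_{i+1}^{-2}\rceil$. At $I$ we keep attaching frequencies $\lambda$ with $s_I(\lambda)\ge\theta_{i+1}$ that are farther than $A_i/|I|$ from all entries seen.
\item \emph{The main list} has cap $D=\lceil600B^8d\rceil$. Put $A=2D^2/\epsilon$. At a good node $I$ we keep attaching frequencies $\lambda$ with $s_I(\lambda)\ge\theta_0$ that are farther than $A/|I|$ from all $\{-1,0,1\}$-combinations of the entries seen.
\end{itemize}

\begin{lem}\label{caps}
The probability that some list reaches its cap above a random point is at most $1/2$.
\end{lem}
\begin{proof}
For a given list, let $X$ be the sum of $|I|$ over its entries $(I,\lambda)$. Then $X/|I_0|$ is the expected number of entries above a point.

Consider list $i$. For each entry take a unimodular multiple $u$ of $1_{I'}e_\lambda$, with $I'$ a child of $I$, such that $\int fu\ge\theta_{i+1}|I|/2$. This $u$ overlaps at most $A_i$ earlier functions, and each such inner product is at most $|I|/(\pi A_i)$. So $\|\sum u\|_2^2\le2X$. Since $\int_{I_0}f^2\le Be^d|I_0|$, Cauchy--Schwarz gives $X\le8\theta_{i+1}^{-2}Be^d|I_0|$. The cap is reached with probability at most $2^{-i-3}$.

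Consider the main list, and choose the child $I'$ in the same way. Shorten $I'$ by $\epsilon|I|/2$ at each end. Convolve its indicator with $D$ normalized indicators of centered intervals of length $\epsilon|I|/D$. This gives $0\le w\le1$, supported in $I'$ and equal to $1$ except on two end intervals of length $\epsilon|I|$. It satisfies $\|w^{(j)}\|_\infty\le(2D/(\epsilon|I|))^j$ for $j\le D$. The end intervals are live, so $|\int fwe_\lambda|\ge\theta_0|I|/4$.

Put $u=\frac{\theta_0}{8B}\,w\operatorname{Re}(\varpi e_\lambda)$, where $|\varpi|=1$ makes $\varpi\int fwe_\lambda$ positive. Since $\log(1+u)\ge u-u^2$,
$$\int f\log(1+u)\ge\theta_0^2|I|/(64B).$$
Let $\Pi=\prod(1+u)$ over all entries. Expand $\Pi-1$ according to the last entry $(I,\lambda)$ in each term. For that entry, the coefficients have total modulus at most $2^D$. Each term is a product of at most $D$ bumps times some $e_\mu$ with $|\mu|>A/|I|$. After $D$ integrations by parts its integral is at most $4^{-D}|I|$. Thus $\int_{I_0}\Pi\le|I_0|+2^{-D}X\le2|I_0|$.

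The inequality $f\log\Pi\le f\log f+\Pi$ now gives $\theta_0^2X/(64B)\le(Bd+2)|I_0|$. The cap is reached with probability at most $1/4$.
\end{proof}

\subsection{Proof of Proposition \ref{model}}
Each node $I$ can serve as the root, with the sum restricted to $I$ and its descendants. Let $\mathcal T<\infty$ be the largest value of the resulting expectation. We may assume that it is attained at $I_0$. By Lemma \ref{caps}, the steps from the first node at which a cap is reached contribute at most $\mathcal T/2$. It suffices to bound the earlier steps by $O(d/B)$.

Let $N=N(x)$ be the maximizing frequency and let $I_k\ni x$ be the node of generation $k$. For $i\ge1$, let $\kappa_i$ be the first $k$ with $s_{I_k}(N)\ge\theta_i$. Let $\kappa_0$ be the first $k$ with $I_k$ good and $s_{I_k}(N)\ge\theta_0$. Truncate these times at the end of the steps under consideration. Steps that precede every $\kappa_i$ vanish. For any $\lambda$,
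\begin{equation}\label{phase}
|\Delta_k(N)-e_{N-\lambda}(x)\Delta_k(\lambda)|+|s_{I_k}(N)-s_{I_k}(\lambda)|\lesssim B|N-\lambda||I_k| .
\end{equation}

\emph{The steps $\kappa_{i+1}\le k<\kappa_i$.} Here $s_{I_k}(N)<\theta_i$, except at bad nodes when $i=0$. By \eqref{bad}, those exceptions cost $O(B^5)$. If the range is nonempty, $N$ is within $A_i/|I_{\kappa_{i+1}}|$ of an entry $\lambda_\eta$ of list $i$ seen at time $\kappa_{i+1}$, where $\eta\le A_i$ is its position.

Bound the first $C\log(A_iB/\theta_i)$ steps trivially. For the rest, \eqref{phase} lets us replace $N$ by $\lambda_\eta$ at total cost $O(\theta_i)$, and gives $s_{I_k}(\lambda_\eta)\le2\theta_i$. Define $b_k(e)=\Delta_k(\lambda_e)$ if the $e$-th entry is seen at $I_k$ and $s_{I_k}(\lambda_e)\le2\theta_i$. Otherwise set $b_k(e)=0$.

The convex function $(|z|^2+\theta_i^2)^{1/2}$ has Hessian $\gtrsim1/\theta_i$ on $|z|\le2\theta_i$, and it is $O(B)$ along the martingale. Therefore $\E[\sum_{j\ge k}|b_j(e)|^2\mid\F_k]\lesssim B\theta_i$. By Lemmas \ref{sel} and \ref{trans}, the range contributes $O(\sqrt{B\theta_i}\log A_i)$. As $\log A_i\lesssim d+2^i\log B$, the sum over $i\ge0$ is $O(d/B)$.

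\emph{The steps $k\ge\kappa_0$.} Let $\lambda_i(y)$ be the $i$-th entry of the main list above $y$, or $0$ if there is none. There is $\xi\in\{-1,0,1\}^D$, supported on the entries seen at time $\kappa_0$, with $|N-\sum\xi_i\lambda_i|\le A/|I_{\kappa_0}|$. Take $\xi=0$ if the range is empty. By \eqref{phase}, we may replace $N$ by $\sum\xi_i\lambda_i$ at cost $O(B\log(AB))$.

For $\zeta\in\{-1,0,1\}^D$, let $Z_k(\zeta)$ be the martingale of the function $f(y)\exp(2\pi iy\sum_i\zeta_i\lambda_i(y))$, stopped as before. From time $\kappa_0$ on, $Z_k(\xi)=z_k(\sum\xi_i\lambda_i)$. By Lemma \ref{trans}, the range contributes $O(\sqrt{DV})$, where $V=\E\sum_k|Z_{k+1}(\xi)-Z_k(\xi)|^2$.

Take $q=D^2$ and $\Gamma=\Z_q^D\times\Z_2$. On each terminal interval $Q$ of the stopped martingale, define $\phi$ as follows. With probability $(2B|Q|)^{-1}\int_Qf$, draw $y\in Q$ with density proportional to $f$, and put $\phi=((\lfloor q\lambda_i(y)y\rfloor)_i,0)$. Otherwise put $\phi=(0,\text{a fair bit})$. Then $Z_k(\zeta)-2B\widehat\beta_k(\zeta,1)$ is a martingale bounded by $O(B/D)$. Apply Lemma \ref{sel} to it, and Lemma \ref{dyB} to $\widehat\beta_k(\xi,1)$. We get
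$$V\lesssim B^2D\log D\;e^{-c_2\sqrt{\log d}} .$$
So $\sqrt{DV}\lesssim B^9d\sqrt{\log d}\,e^{-c_2\sqrt{\log d}/2}\lesssim d/B$. \qed

\section{The conflict. The Main Lemma}\label{conf}

From now on $\log|\Gamma|\le n$. For laws $\nu,U$ on $\Gamma$, define the \emph{growth}
$$g(\nu\mid U)=H(\nu*U)-H(U).$$
It is the mutual information between a sample of $\nu$ and that sample with noise $U$ added. So it is concave in $\nu$, and it decreases when $U$ is replaced by $U*U'$. In particular $g(\nu\mid\nu^{*t})\le n/t$. The same holds on $G$. We write $\check\nu$ for the reflection of $\nu$.

For laws $\nu$ on $\Gamma$ and $\gamma$ on $G$, let $X(\zeta,\phi)=\sqrt{\nu(\zeta)\gamma(\phi)}\,\chi_\zeta(\phi)$ and $\sigma(\nu,\gamma)=XX^*$. This is a density matrix. The \emph{conflict} is its von Neumann entropy,
$$\cE(\nu,\gamma)=-\operatorname{tr}\sigma\log\sigma .$$
For uniform laws on two subgroups, it is the logarithm of the rank of their character table.

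We use the following standard facts \cite{Wa}. Von Neumann entropy is concave and subadditive. Conditional entropy is concave. Quantum relative entropy decreases under channels and is at least half the squared trace norm of the difference. Finally, $\|\sqrt\sigma-\sqrt{\sigma'}\|_{S^2}^2\le\|\sigma-\sigma'\|_{S^1}$ (Powers--St\o rmer).

\begin{lem}\label{calc}
The conflict is concave in each argument, and invariant under translation and reflection of $\nu$. Moreover:
\begin{enumerate}
\item $\cE(\nu,\gamma)\le\cE(\nu*\nu',\gamma)\le\cE(\nu,\gamma)+\min\{\cE(\nu',\gamma),\,g(\nu'\mid\nu)\}$.
\item $\cE(\nu*\nu',\cdot)-\cE(\nu,\cdot)$ is concave.
\item If $\gamma=\E\gamma'$, then $\E\|\sigma(\nu,\gamma')-\sigma(\nu,\gamma)\|_{S^1}^2\le2(\cE(\nu,\gamma)-\E\,\cE(\nu,\gamma'))$.
\item Put $\psi_s=\sqrt\gamma\,\chi_s$ and $\psi'_s=\sqrt{\gamma'}\,\chi_s$ in $\ell^2(G)$. Some unitary $V$ satisfies $\sum_s\nu(s)\|V\psi_s'-\psi_s\|^2\le\|\sigma(\nu,\gamma')-\sigma(\nu,\gamma)\|_{S^1}$.
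\end{enumerate}
\end{lem}
\begin{proof}
The matrix $XX^*$ is affine in $\gamma$, the matrix $X^*X$ is affine in $\nu$, and they have the same spectrum. This gives concavity. Translation and reflection of $\nu$ preserve the spectrum. The first inequality in (1) follows.

We have $\sigma(\nu,\gamma)=\sum_\phi\gamma(\phi)v_\phi v_\phi^*$, where $v_\phi(\zeta)=\sqrt{\nu(\zeta)}\chi_\zeta(\phi)$. The vectors $v_\phi$ for $\nu*\nu'$ have the same Gram matrix as the tensor products of the vectors for $\nu$ and for $\nu'$. So subadditivity gives the bound by $\cE(\nu',\gamma)$, and concavity of conditional entropy gives (2).

The difference $\cE(\nu*\nu',\gamma)-\cE(\nu,\gamma)$ is the average, over $\zeta\sim\nu'$, of the relative entropy of the state $X^*X$ of $\delta_\zeta*\nu$ to that of $\nu*\nu'$. These states are the images of the classical laws under one channel. So the average is at most $g(\nu'\mid\nu)$.

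In (3), the right side is twice an average relative entropy. For (4), use the polar decompositions of the two square matrices $X$ and the Powers--St\o rmer inequality.
\end{proof}

\noindent\textbf{Main Lemma.} \emph{Let $1\le t\le n$ and $\delta^{-1}\ge2$ be integers, and put $q=16t^2\delta^{-2}$. Suppose that $|\widehat\gamma|\ge\delta$ on the support of $\nu$. Then there are laws $\nu'\le2\delta^{-2q}\nu$ and $\gamma'\le\delta^{-2}\gamma$ with}
$$\cE(\nu',\gamma')\lesssim nt^{-1/2}+t\log(1/\delta).$$

\begin{proof}
\emph{Step 1: an extremal vector.} Among unit vectors $f\in L^2(\gamma)$, choose one maximizing $A=\|a\|_{L^{2q}(\nu)}$, where $a(\zeta)=\E_\gamma[\chi_\zeta f]$. Testing $f=1$ shows $A\ge\delta$. The Lagrange equation is $A^{2q}\bar f=\E_\nu[|a|^{2q-2}\bar a\chi_\zeta]$, so $|f|\le1/\delta$. Put $\gamma'=|f|^2\gamma$ and $\nu_0=A^{-2q}|a|^{2q}\nu$. Let $\nu'$ be $\nu_0$ conditioned on $\{|a|\ge\delta/2\}$, a set of $\nu_0$-measure at least $1/2$.

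Write $\chi_\zeta/a(\zeta)=\bar f+h_\zeta$. Then $\E_\gamma[h_\zeta f]=0$, and $\|h_\zeta\|^2\le4\delta^{-2}$ on the support of $\nu'$. Put $z(\zeta,\zeta')=\E_\gamma[h_\zeta\bar h_{\zeta'}]$ and $\varepsilon=2t/q$. For $|w|=1$ and $\zeta'$ in the support of $\nu'$, compare $f$ with $f+\varepsilon w\bar h_{\zeta'}$. Maximality gives
$$\E_{\zeta\sim\nu_0}|1+\varepsilon wz|^{2q}\le(1+4\varepsilon^2\delta^{-2})^q\le e .$$
We have $\binom tj2^j\le\binom qj\varepsilon^j$. So Cauchy--Schwarz and Parseval give
$$(1+|z|)^{2t}\le2\sum_j\tbinom tj^2(2|z|)^{2j}\le2\,\E_{|w|=1}|1+\varepsilon wz|^{2q}.$$
Therefore $\E_{\nu'\times\nu'}|1+z|^{2t}\le16$. Define $\mathcal B:L^2(\gamma^{\otimes t})\to L^2(\nu')$ by
$$\mathcal BF(\zeta)=a(\zeta)^{-t}\,\E_{\gamma^{\otimes t}}\big[F(\phi_1,\dots,\phi_t)\,\chi_\zeta(\phi_1+\dots+\phi_t)\big].$$
The kernel of $\mathcal B\mathcal B^*$ is $(1+z)^t$, so $\|\mathcal B\|\le2$. Also $\mathcal B(f^{\otimes t})=1$.

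\emph{Step 2: absorbing one more summand.} Let $\phi_0,\dots,\phi_t$ be independent with law $\gamma'$. Put $\tau=\phi_1+\dots+\phi_t$, $\mu=\gamma'^{*t}$, $\mu^+=\mu*\gamma'$ and $\kappa=nt^{-1/2}$. The variable $Y=\log(\mu(\tau)/\mu^+(\tau+\phi_0))$ has mean $g(\gamma'\mid\mu)\le n/t$. Since $\E e^{-Y}\le1$, its negative part has mean at most $1$. So the event
$$\Omega=\Big\{Y\le\kappa,\ \ \prod_{i\ge1}|f(\phi_i)|\ge e^{-\kappa}\Big\}$$
fails with probability at most $(n/t+1)/\kappa+e^{-2\kappa}\le3t^{-1/2}$. With $\phi_0$ as a parameter, write
$$\chi_\zeta(\phi_0)=\chi_\zeta(\phi_0)\,\mathcal B(1_\Omega f^{\otimes t})(\zeta)+\chi_\zeta(\phi_0)\,\mathcal B(1_{\Omega^c}f^{\otimes t})(\zeta).$$
The second kernel has squared norm at most $12t^{-1/2}$ in $L^2(\nu'\times\gamma')$. The first has the form $a(\zeta)^{-t}\sum_v\chi_\zeta(v)c(v,\phi_0)$. On $\Omega$ we have $\prod|f(\phi_i)|\le e^\kappa\prod|f(\phi_i)|^2$ and $Y\le\kappa$, so $|c(v,\phi_0)|\le e^{2\kappa}\mu^+(v)$. Hence the first kernel has trace norm at most $R=(2/\delta)^te^{2\kappa}$.

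It follows that the eigenvalues of $\sigma(\nu',\gamma')$ beyond the first $\lceil R^2t\rceil$ have sum $O(t^{-1/2})$. Thus $\cE(\nu',\gamma')\le\log(2\lceil R^2t\rceil)+O(nt^{-1/2})$.
\end{proof}

\section{Regularization}\label{reg}

We begin the proof of Theorem B. By repeating the last $\sigma$-algebra, we may assume that $n$ is a large power of two. Let $J$ be the largest even integer with $640J(J+1)\le\log_2n$, and put
$$\delta=16^{-J},\quad L=\delta^{-1},\quad K=\delta^{-8},\quad\Theta=K^{J+1},\quad T_j=\delta^{-3}nK^{-j}.$$
Then $\Theta^{20}\le n$ and $J\approx\sqrt{\log n}$. We shall prove the bound $O(ne^{-J/600})$.

For $0\le j\le J$, divide $[0,n]$ into \emph{$j$-blocks} of length $nK^{-j}$. Divide it also into \emph{windows} $[a,b]$ of length $L$. Let $k_j$ be the start of the $j$-block containing the step from $k$ to $k+1$, with $n_j=n$. When a window is fixed, $k_j$ refers to $k=a$.

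We attach \emph{labels} to $\xi$ and $\phi$. Suppose that the law of $\xi$, given $\F_k$ and its current label, is $\alpha=p\alpha'+(1-p)\alpha''$. To \emph{split} is to append a bit, drawn with fresh randomness, that equals $1$ with probability $p\alpha'(\xi)/\alpha(\xi)$. The new conditional laws are $\alpha'$ and $\alpha''$. The same applies to $\phi$.

The decision to split will depend only on $\F_k$ and the current label. The expected number of splits will be finite, so the labels are almost surely finite strings. If $\ell(k)$ is the label at time $k$, telescoping $H(\ell(k)\mid\F_k)$ gives
\begin{equation}\label{bits}
\sum I(\ell(k);\F_{k'}\mid\F_k)\le\E[\text{total number of bits}],
\end{equation}
where the sum is over any family of nonoverlapping intervals $[k,k']$.

\subsection{The variable $\phi$}

\begin{lem}\label{yreg}
There are labels $W_k$ for $\phi$ with the following properties. Put $\G_k=\F_k\vee\sigma(W_k)$ and $\gamma_k=\law(\phi\mid\G_k)$. There are $\G_k$-measurable laws $U_k$ on $\Gamma$, each obtained from the previous one by convolution, such that:
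\begin{enumerate}
\item the expected number of bits is at most $2\Theta^2\delta^{-2}$;
\item $g(\nu\mid U_k)\le n\Theta^{-2}$ for every law $\nu$ on $\Sigma_k=\{\zeta:|\widehat\gamma_k(\zeta)|\ge\delta\}$;
\item $\E\,\cE(U_k,\gamma_k)\le nK^{-J}$.
\end{enumerate}
\end{lem}
\begin{proof}
Start with $U=\delta_0$. At each time, repeat the following while (2) fails for the current $\gamma$ and $U$. Choose $\nu$ maximizing $g(\nu\mid U)$ among the laws in (2). Apply the Main Lemma with $t=\Theta^8$, and split off the part $\delta^2\gamma'$ of $\gamma$. If the new bit is $1$, replace $U$ by $U*\nu'$.

By the optimality of $\nu$, we have $\KL(\delta_\zeta*U\,\|\,\nu*U)=g(\nu\mid U)$ for all $\zeta$ in its support. Hence
$$g(\nu'\mid U)=g(\nu\mid U)-\KL(\nu'*U\,\|\,\nu*U)\ge n\Theta^{-2}-\log(2\delta^{-2q})\ge\tfrac12n\Theta^{-2}.$$
Since $H(U)\le n$, there are at most $2\Theta^2$ replacements. Each split causes one with probability $\delta^2$. This proves (1).

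By concavity, neither splitting nor the passage of time increases $\E\,\cE(U,\gamma)$. By Lemma \ref{calc}(1), a replacement increases the conflict by at most $\cE(\nu',\gamma')\lesssim n\Theta^{-4}$. This proves (3).
\end{proof}

\subsection{The variable $\xi$}
For laws $\alpha,P$ on $\Gamma$, put
$$\cost(P,\alpha)=H(P)+\Theta\,g(\alpha\mid P),\qquad\Phi(\alpha)=\min_P\cost(P,\alpha).$$
Both are concave in $\alpha$, and $0\le\Phi\le n$. Call $\alpha$ \emph{$T$-regular} if every decomposition $\alpha=p\alpha'+(1-p)\alpha''$ satisfies
$$\Phi(\alpha)\le p\Phi(\alpha')+(1-p)\Phi(\alpha'')+T .$$

We construct labels $\ell_j(k)$, $0\le j\le J$, where $\ell_j$ records the splits at all levels up to $j$. At each time $k$, treat the levels in increasing order. At level $j$, split along decompositions that violate regularity until $\law(\xi\mid\F_k,\ell_j(k))$ is $T_j$-regular.

Each split at level $j$ lowers the conditional expectation of $\Phi$ at that level by more than $T_j$, and nothing raises it. Therefore
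\begin{equation}\label{xbits}
\ell_j(n)\text{ has on average at most }\sum_{i\le j}n/T_i\le2\delta^3K^j\text{ bits}.
\end{equation}

We abbreviate $\ell_j=\ell_j(k_j)$. The \emph{pool} $P_{\ell_j}$ is a fixed minimizer of the cost for $\alpha=\law(\xi\mid\F_{k_j},\ell_j)$. It satisfies $g(\alpha\mid P_{\ell_j})\le n/\Theta$. We say that $\ell_j$ is \emph{compatible} if
$$\cE(P_{\ell_j},\gamma_{k_j})\le5T_j/\delta .$$

\subsection{Two auxiliary laws}
For a window $[a,b]$, let $\PP_b$ be the following law. The $\sigma$-algebra $\G_b$ has its true law. The variable $\xi$ and its labels up to time $b$ have their true law given $\F_b$, and are conditionally independent of $\G_b$ given $\F_b$.

Under the law $\Q$, the process $(\G_k)$ again has its true law, but the labels are drawn afresh. At the start of each $j$-block we draw $\ell_j$ from its true conditional law given $\F_{k_j}$ and the current $\ell_{j-1}$, using independent randomness. If the conditioning event is null, we draw a dummy label and declare it incompatible. Under $\Q$, the process $\gamma_k$ is still a martingale after the drawn labels are added to the filtration.

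Restrict both laws to $(\G_b,\ell_0,\dots,\ell_J)$. By the chain rule,
$$\KL(\PP_b\|\Q)=\sum_jI(\ell_j;\F_b\mid\F_{k_j},\ell_{j-1})\le\sum_jI(\ell_j;\F_b\mid\F_{k_j}).$$
By \eqref{bits} and \eqref{xbits}, the average of this over the windows is at most $2(J+1)\delta^3$. So
\begin{equation}\label{TV}
\text{the average of }\|\PP_b-\Q\|_1\text{ over the windows is }O(\delta).
\end{equation}

\begin{lem}\label{compat}
Let $\Sigma=\bigcup_{a\le k\le b}\Sigma_k$. On average over the windows, the $\PP_b$-probability that $\xi\in\Sigma$ and some $\ell_j$ is incompatible is $O(J\delta)$.
\end{lem}
\begin{proof}
Fix $j$, and put $P=P_{\ell_j}$ and $\alpha=\law(\xi\mid\F_b,\ell_j)$. Consider the nonnegative quantities
$$\cost(P,\alpha)-\Phi(\alpha),\qquad H(U_b)-H(U_{k_j}),\qquad\cE(U_{k_j},\gamma_{k_j}).$$
By concavity, the mean of the first is at most the decrease of $\E\Phi$ at level $j$ over the $j$-block. The mean of the second is at most the increase of $\E H(U)$ over the block. With Lemma \ref{yreg}(3), all three have average mean at most $nK^{-j}=\delta^3T_j$.

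So, outside average probability $O(\delta^3)$, all three are at most $T_j$. By \eqref{xbits} we may also assume that no split at a level up to $j$ occurred in $(k_j,b]$. That event is determined by $\F_b$ and $\ell_j$, and on it $\alpha$ is $T_j$-regular.

If $p=\alpha(\Sigma)<\delta$, then $\xi\in\Sigma$ has conditional probability less than $\delta$. Suppose that $p\ge\delta$, and let $\alpha'$ be $\alpha$ conditioned on $\Sigma$. It is a mixture of at most $L+1$ laws covered by Lemma \ref{yreg}(2). Hence
$$\Theta\,g(\alpha'\mid U_b)\le\Theta(n\Theta^{-2}+\log(L+1))\le T_j .$$
Let $S\sim P$ and $S'\sim U_b$ be independent, and let $P'$ be the law of $S$ given $S-S'$. Then $\E H(P')=H(P)-g(\check P\mid U_b)$. For an independent $\xi'\sim\alpha'$,
$$\E\,g(\alpha'\mid P')=I(\xi';\xi'+S,\xi'+S')\le g(\alpha'\mid P)+g(\alpha'\mid U_b).$$
So $\Phi(\alpha')\le\cost(P,\alpha')-g(\check P\mid U_b)+T_j$. Use $P$ itself for the complementary part of $\alpha$. Regularity and the concavity of the cost give
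$$p\,\big(g(\check P\mid U_b)-T_j\big)\le T_j+\cost(P,\alpha)-\Phi(\alpha)\le2T_j .$$
Next, $g(\check P\mid U_{k_j})\le g(\check P\mid U_b)+H(U_b)-H(U_{k_j})$. Finally Lemma \ref{calc}(1) gives
$$\cE(P,\gamma_{k_j})\le\cE(U_{k_j},\gamma_{k_j})+g(\check P\mid U_{k_j})\le3T_j+2T_j/\delta\le5T_j/\delta .$$
Thus $\ell_j$ is compatible. Sum over $j$.
\end{proof}

\section{The cascade}\label{casc}

\subsection{Views}
A \emph{view} $O$ is a channel $\zeta\mapsto(\zeta+S,Z)$, where the noise $(S,Z)$ has a fixed finitely supported law and $S\in\Gamma$. For a law $R$ on $\Gamma$, the view $O\wedge R$ shows in addition $\zeta+S_R$, with independent noise $S_R\sim R$. Equivalently, it appends $S_R-S$ to $Z$.

With $\zeta$ uniform on $\Gamma$, define
$$g(O\mid R)=I(\zeta;\zeta+S_R\mid O),\qquad\dist(O,O')=\inf I(\zeta;O\mid O').$$
The infimum is over all couplings of the two noises. If $\nu^z=\law(S\mid Z=z)$, then $g(O\mid R)=\E_Z\,g(\check\nu^Z\mid R)$. We write $I_\alpha(O)$ for the mutual information between input and output when the input has law $\alpha$.

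\begin{lem}\label{views}
The following hold.
\begin{enumerate}
\item $\dist(O,O'')\le\dist(O,O')+\dist(O',O'')$.
\item $I_\alpha(O)\le I_\alpha(O')+\dist(O,O')$ and $I_\alpha(O\wedge R)\le I_\alpha(O)+g(\alpha\mid R)$.
\item $\dist(O\wedge R,O'\wedge R)\le\dist(O,O')$.
\item $\dist(O,O'\wedge R)\le\dist(O,O')+g(O\mid R)-g(O'\mid R)$.
\item $\dist(O\wedge R,O\wedge(R*P))\le g(O\mid R)-g(O\mid R*P)$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), glue two couplings so that $O$ and $O''$ are independent given $(\zeta,O')$. Then
$$I(\zeta;O\mid O'')\le I(\zeta;O'\mid O'')+I(\zeta;O\mid O',O'')\le I(\zeta;O'\mid O'')+I(\zeta;O\mid O').$$
For (2), the quantity $I(\zeta;O\mid O')$ is concave and translation invariant in the input law. So it is largest for the uniform law. The second claim follows from conditional independence given the input.

For (3) and (4), put $Y=\zeta+S_R$. The chain rule gives
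$$I(\zeta;O\mid O',Y)=I(\zeta;O\mid O')+I(\zeta;Y\mid O,O')-I(\zeta;Y\mid O').$$
Since $Y$ is independent of $(O,O')$ given $\zeta$, the middle term is at most both $g(O\mid R)$ and $g(O'\mid R)$. For (5), obtain the second observation from $Y$ by adding noise $P$.
\end{proof}

\subsection{Construction}
Put $m=J/2$. Fix a \emph{pattern} $0\le j_1<\dots<j_m<J$, together with offsets $\tau_1,\dots,\tau_m\in\{1,\dots,K\}$, and set $j_{m+1}=J$. In this section all laws are the true laws.

For a view $O$ and a time $k$, define recursively
\begin{align*}
F_m(O,k)&=I_\alpha(O),\qquad\text{where }\alpha=\law(\xi\mid\F_k,\ell_J),\\
F_{i-1}(O,k)&=\inf_{O'}\Big\{\dist(O,O')+64\,\E[F_i(O',k)\mid\F_k,\ell_{j_i}]\Big\}.
\end{align*}
The labels are those of the blocks containing $k$. By concavity and induction, $F_i(O,\cdot)$ is a nonnegative supermartingale for the filtration generated by $\F_k$ and $\ell_{j_{i+1}}$. Let $O_0$ be the noiseless view. Choosing uniform noise shows that $F_0(O_0,0)\le n$.

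The \emph{$0$-stretch} is $[0,n]$. Consider a $j_i$-block inside an $(i-1)$-stretch. Its \emph{$i$-stretch} $[k',k'']$ runs from the start of its $\tau_i$-th $(j_i+1)$-block to its end. At time $k'$ choose a view $O_i$ that attains the infimum defining $F_{i-1}(O_{i-1},k')$ up to $1$. Keep it throughout the stretch.

\begin{lem}\label{budget}
Summing over the $J$-blocks $[k',k'']$ contained in $m$-stretches,
$$\sum I\big(O_m(\xi);\F_{k''}\mid\F_{k'},\ell_J\big)\le8^{-J}n+K^J .$$
\end{lem}
\begin{proof}
Let $D_i$ be the sum, over the $i$-stretches, of $\E[F_i(O_i,k')-F_i(O_i,k'')]$. Then $D_0\le n$. At the end of an $i$-stretch, $O_i$ is still a competitor in the definition of $F_{i-1}$. So the expected decrease of $F_{i-1}(O_{i-1},\cdot)$ over the stretch is at least $64$ times that of $F_i(O_i,\cdot)$, minus $1$. The supermartingale property gives $64D_i\le D_{i-1}+K^J$. Hence $D_m\le64^{-m}n+K^J$.

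By the chain rule and concavity, the expected decrease of $F_m$ over a $J$-block is at least the stated mutual information.
\end{proof}

\begin{lem}\label{dens}
Let $k'$ be the start of an $i$-stretch, and let $P=P_{\ell_{j_i+1}}$ be the pool at time $k'$. For every law $R$ on $\Gamma$,
$$g(O_i\mid R)\le g(O_{i-1}\mid R)+64\,\E\big[g(O_i\mid R)-g(O_i\mid R*P)\,\big|\,\F_{k'},\ell_{j_i}\big]+2\cdot8^Jn/\Theta .$$
\end{lem}
\begin{proof}
Omit the time $k'$, and let $\alpha=\law(\xi\mid\F_{k'},\ell_J)$. Parts (1)--(3) of Lemma \ref{views} and downward induction on $i$ give, for all views and all laws $R'$,
\begin{align*}
F_i(O)&\le F_i(O')+\dist(O,O'),\\
F_i(O\wedge R')&\le F_i(O)+64^{m-i}\,\E[g(\alpha\mid R')\mid\F_{k'},\ell_{j_{i+1}}].
\end{align*}
The label $\ell_{j_{i+1}}$ determines $P$, so we may take $R'=R*P$. Lemma \ref{views}(5) yields
$$F_i(O_i\wedge R)\le F_i(O_i)+g(O_i\mid R)-g(O_i\mid R*P)+64^{m-i}\,\E[g(\alpha\mid P)\mid\F_{k'},\ell_{j_{i+1}}].$$
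By concavity, $g(\alpha\mid P)$ has mean at most $n/\Theta$ given $\F_{k'}$ and $\ell_{j_i+1}$. Now test the near-minimality of $O_i$ against $O_i\wedge R$, and use Lemma \ref{views}(4).
\end{proof}

\section{Treatment of the error terms}\label{err}

Fix a window and $a\le k\le b$. Uniformly in $\zeta$,
$$|\E[\widehat\gamma_k(\zeta)\mid\F_b]-\widehat\beta_k(\zeta)|\le\|\law(W_k\mid\F_b)-\law(W_k\mid\F_k)\|_1 .$$
By Pinsker's inequality, \eqref{bits} and Lemma \ref{yreg}(1), the squares of these errors have total expectation $O(L\Theta^2\delta^{-2})=O(\delta n)$. By Jensen's inequality, it now suffices to bound
$$\sum_{\text{windows}}\E_{\PP_b}Q,\qquad\text{where}\quad Q=\sum_{a\le k<b}|\widehat\gamma_{k+1}(\xi)-\widehat\gamma_k(\xi)|^2\le4L .$$
If $\xi\notin\Sigma$, then $Q\le4\delta^2L$. By Lemma \ref{compat}, at a cost $O(J\delta n)$ we may assume that all the labels are compatible.

Let $0\le j<J$. The start $k'$ of a $(j+1)$-block is \emph{dense} if
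$$\Q(\ell_{j+1}\text{ is compatible}\mid\G_{k'},\ell_j)\ge127/128 .$$
For a given window, stage $j$ is \emph{good} if at least $K/4$ of the $(j+1)$-blocks in its $j$-block, up to and including its own, have dense starts.

\begin{lem}\label{count}
On average over the windows, the $\Q$-probability that all labels are compatible and fewer than $J/2$ stages are good is at most $e^{-J/600}$.
\end{lem}
\begin{proof}
Put $\vartheta=128/127$. Set $X_j=0$ if $\ell_{j+1}$ is incompatible. Otherwise set $X_j=1$ if stage $j$ is good, and $X_j=\vartheta$ if it is not.

Given the past at the start of a $(j+1)$-block, $X_j$ has mean at most $1$, unless that start is dense and the stage is not good. This exception occurs for at most $K/4$ of the $K$ sub-blocks, and then the mean is at most $\vartheta$. So the average mean over a $j$-block is at most $1+(\vartheta-1)/4$.

Iterating from the finest stage upward, the average of $\E\prod_jX_j$ is at most $(1+1/508)^J$. On the event in question, $\prod_jX_j\ge\vartheta^{J/2}$. Markov's inequality finishes the proof.
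\end{proof}

By \eqref{TV}, this event contributes $O(ne^{-J/600})$. It remains to treat the event that at least $m=J/2$ stages are good.

Given a pattern and offsets, say that a window is \emph{captured} if it lies in an $m$-stretch and, for each $i$, the $i$-stretch containing it has a dense start. Denote this event by $\mathcal A$. It is determined by $\G_a$ and the labels $\ell_0,\dots,\ell_J$.

Choose the pattern and the offsets uniformly and independently. A window with at least $m$ good stages is captured with probability at least $2^{-J}4^{-m}=4^{-J}$. So Theorem B follows from the next proposition.

\begin{prop}\label{mainprop}
For every pattern and all offsets, $\sum_{\textup{windows}}\E_{\PP_b}[1_{\mathcal A}Q]\lesssim8^{-J}n$.
\end{prop}

\section{Treatment of the main term}\label{main}

\subsection{The noise has little conflict}
For a view $O$ with conditional noises $\nu^z$, put $\cE(O,\gamma)=\E_Z\,\cE(\nu^Z,\gamma)$.

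\begin{lem}\label{flux}
$\sum_{\textup{windows}}\E_\Q\big[1_{\mathcal A}\,(\cE(O_m,\gamma_a)-\cE(O_m,\gamma_b))\big]\lesssim\delta^3n$.
\end{lem}
\begin{proof}
Call an $i$-stretch \emph{active} if it and the stretches containing it have dense starts. Put $R_0=\delta_0$, $\varepsilon_0=0$ and $\varepsilon_i=4(\varepsilon_{i-1}+2\cdot8^Jn/\Theta)$. At the start of each active $i$-stretch we construct a law $R_i$ with $g(O_i\mid R_i)\le\varepsilon_i$.

Begin with $R=R_{i-1}$, and suppose that $x=g(O_i\mid R)>\varepsilon_i$. By Lemma \ref{dens},
$$\tfrac34x\le64\,\E\big[g(O_i\mid R)-g(O_i\mid R*P)\,\big|\,\F_{k'},\ell_{j_i}\big].$$
The incompatible labels have probability at most $1/128$, so they contribute at most $x/2$ to the right side. Hence some compatible pool $P$ lowers $x$ by at least $x/256$. Replace $R$ by $R*P$ and repeat. Initially $x\le n$, so we obtain $R_i$ after $O(\log n)$ steps.

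By Lemma \ref{calc}(1), the decrease of $\cE(R_i,\gamma_k)$ over the stretch exceeds that of $\cE(R_{i-1},\gamma_k)$ by at most $O(\log n)\,T_{j_i+1}/\delta$. There are at most $K^{j_i}$ such stretches. For fixed $R$, the process $\cE(R,\gamma_k)$ is a supermartingale under $\Q$, so its expected decrease over a stretch dominates that over the active stretches inside it. By induction, the total expected decrease of $\cE(R_m,\gamma_k)$ over the active $m$-stretches is
$$O(J\log n\cdot\delta^{-4}n/K)=O(\delta^3n).$$

By Lemma \ref{calc}(2), the expected decrease of $\cE(\check\nu^z,\gamma_k)$ over a stretch is at most that of $\cE(\check\nu^z*R_m,\gamma_k)$. By Lemma \ref{calc}(1), this is at most the decrease of $\cE(R_m,\gamma_k)$ plus $g(\check\nu^z\mid R_m)$. Average in $z$. The extra terms total at most $K^J\varepsilon_m\lesssim K^J16^Jn/\Theta\le\delta^3n$.
\end{proof}

\subsection{Proof of Proposition \ref{mainprop}}
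Fix a window in an $m$-stretch. Freeze $\G_a$, and treat $\ell_J$ as a parameter. These data determine the view $O_m$, with noise $(S,Z)$. Put $\psi_s^k=\sqrt{\gamma_k}\,\chi_s$ and
$$\varepsilon=\E_Z\|\sigma(\nu^Z,\gamma_b)-\sigma(\nu^Z,\gamma_a)\|_{S^1}\le2 .$$
By Lemma \ref{calc}(4), there are $\G_b$-measurable unitaries $V_z$ with
$$\E_{S,Z}\|V_Z\psi_S^b-\psi_S^a\|^2\le\varepsilon .$$
Define Hilbert-valued martingales, bounded by $1$, by $X_k(z,v)=\E[V_z\psi_v^b\mid\G_k]$.

For all $\zeta,s,z$ we have $\widehat\gamma_b(\zeta)=\langle V_z\psi^b_{\zeta+s},V_z\psi_s^b\rangle$. Average over $(S,Z)$ and condition on $\G_k$. Uniformly in $\zeta$, this gives
$$\big|\widehat\gamma_k(\zeta)-\E_{S,Z}\langle X_k(Z,\zeta+S),\psi_S^a\rangle\big|\le\E[\varepsilon\mid\G_k]^{1/2}.$$
Consequently
\begin{equation}\label{two}
Q\le3\,\E_{S,Z}\sum_{a\le k<b}\|(X_{k+1}-X_k)(Z,\xi+S)\|^2+6\sum_{a\le k\le b}\E[\varepsilon\mid\G_k].
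\end{equation}

For the first term, apply Lemma \ref{sel} conditionally on $\G_a$, with the index $\eta=(\ell_J,Z,\xi+S)$ and $\mu=\law(\eta\mid\F_a)$. Under $\PP_b$, the law of $\eta$ given $\G_b$ is $\law(\eta\mid\F_b)$. So this term has expectation $O(1+I(\eta;\F_b\mid\F_a))$.

The mutual informations add up along each $J$-block, by the chain rule. Split $\eta$ into the label and the view. By \eqref{bits}, \eqref{xbits} and Lemma \ref{budget}, the total over the windows is
$$O(n/L+K^J+8^{-J}n)=O(8^{-J}n).$$

The second term of \eqref{two} is $O(L)$ and depends only on $\G_b$ and the labels. By \eqref{TV}, we may pass to the law $\Q$ at a total cost $O(\delta n)$. Under $\Q$, the labels and $\mathcal A$ are known at time $a$. So the remaining contribution is $O(L\sum\E_\Q[1_{\mathcal A}\varepsilon])$. By Cauchy--Schwarz, Lemma \ref{calc}(3) and Lemma \ref{flux}, this is
$$O\big(L\,(n/L)^{1/2}(\delta^3n)^{1/2}\big)=O(\delta n).$$
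This proves Proposition \ref{mainprop}. Theorem B, Theorem A and the Main Theorem follow. \qed

\section{Final remarks}

1) The square root in the exponent has a single source. Each of the $J$ stages gains a constant factor. But each must span a ratio $K=\delta^{-8}$ of times, so that the losses are negligible next to the final gain. This forces $J^2\lesssim\log n$. An argument with bounded $K$ would give convergence in $L(\log L)^{1-c}$. We do not have one.

2) Together with \cite{Ga}, the Main Theorem places the threshold for almost everywhere convergence between $L\sqrt{\log L}$ and $L\log L\exp(-c\sqrt{\log\log L})$. Closing this gap is the problem posed by Conjecture 1 of \cite{Li2}.

\end{document}
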